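\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\enc}{\mathsf{enc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}

\title{Error Correction for Message Streams Below the Quadratic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice streams an encoding of $x\in\{0,1\}^n$ to Bob, who has $s$ bits of memory and must recover $x$ in order, for instance to run a streaming algorithm on it. If a constant fraction of the stream is corrupted by an adversary who knows the codeword, the optimal length is known to be roughly $n^2/s$.

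We show that this barrier falls when Alice may toss private coins on which the noise does not depend, and that another polynomial barrier takes its place. There is a constant $\alpha$ with $1<\alpha<1.958$ such that, for every noise rate in $(0,\frac12)$ and every $s\ge\polylog(n)$, the optimal length is $s\,(n/s)^{\alpha}\cdot n^{\pm o(1)}$. In particular, every streaming algorithm can be protected against such noise with a stream of length $O(n^{1.96})$, an additive $\polylog(n)$ cost in space, and no shared randomness. The same exponent is achievable against efficient adversaries given a shared key, and against small-memory adversaries with no setup.
\end{abstract}

\tableofcontents

\section{Introduction}

Picture a small device, Bob, listening to a long broadcast from Alice. The broadcast carries a message $x=x_1\ldots x_n$ that Bob has to consume in order, say as the input of a streaming algorithm. A constant fraction of the broadcast is corrupted, Bob cannot ask for anything to be resent, and he has only $s\ll n$ bits of memory. How long does the broadcast have to be?

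Gupta and Zhang~\cite{GZ23} introduced this question. They showed that length $n^{4+\delta}$ suffices to run any streaming algorithm with a polylogarithmic factor more space. Gupta, Guruswami and Singhal~\cite{GGS24} brought the length down to nearly $n^2/s$, and proved that $\Omega(n^2/s)$ bits are necessary if Bob is to write out $x$ in order with high probability. Both constructions tolerate a $\frac14-\eps$ fraction of errors.

That lower bound uses an adversary who knows the codeword. It says nothing about noise that is arbitrary but unrelated to Alice's coin tosses, such as outages of unknown lengths at unknown times. The usual treatment of such noise is to permute the codeword at random, so that the errors are spread evenly. Bob has no room to undo a permutation. The known results therefore allowed any answer between $n$ and $n^2/s$.

We show that the answer is polynomially far from both. Randomness lets Alice beat the quadratic bound by a polynomial factor, but no amount of it brings her close to linear length. A single exponent describes the optimal length at all constant noise rates and all memory sizes.

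\subsection{The Model}

A \emph{stream code} of length $m$ and space $s$ has two parts:
\begin{itemize}
\item A randomized encoder $\enc:\{0,1\}^n\to\{0,1\}^m$.
\item A decoder $\dec$ that reads its input once, uses $s$ bits of memory, and writes from left to right on a write-only tape.
\end{itemize}
The code \emph{tolerates oblivious noise of rate $p$} with failure probability $\tau$ if, for every $x$ and every $e\in\{0,1\}^m$ of weight at most $pm$,
\[
\Pr[\dec(\enc(x)\oplus e)=x]\ge 1-\tau .
\]
The pattern $e$ may depend on the message and on the code, but not on the coins. For a deterministic encoder this is the adversarial model of~\cite{GGS24}.

\subsection{Our Results}

Our main theorem gives upper and lower bounds with the same exponent.

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $\alpha$, with $1<\alpha<1.958$, such that the following hold for every fixed $p\in(0,\frac12)$ and all large $n$.
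\begin{enumerate}
\item[(a)] For every fixed $\eta>0$ and every $\log^C n\le s\le n$, there is a stream code of space $O(s)$ and length
\[
m=O\!\left(s\,(n/s)^{\alpha+\eta}\log^C n\right)
\]
that tolerates oblivious noise of rate $p$ with failure probability $n^{-3}$. The encoder and decoder run in polynomial time, and the decoder is deterministic.
\item[(b)] For $\log n\le s\le n$, every stream code of space $s$ that tolerates oblivious noise of rate $p$ with failure probability $\frac13$ has length
\[
m\ge s\,(n/s)^{\alpha}\cdot 2^{-O(\sqrt{\log n}\,(\log\log n)^2)} .
\]
This holds even for erasures, for non-uniform decoders with unlimited time, and when both parties have free access to unlimited shared randomness.
\end{enumerate}
\end{theorem}

The constant $\alpha$ is an infimum over finite combinatorial objects that we call gadgets (Definition~\ref{def:gadget}). Every gadget gives a code, and part~(b) says that no other kind of code does better by a polynomial factor.

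\paragraph{Streaming Algorithms.} Taking $s=\log^Cn$ and handing the decoder's output to an algorithm, bit by bit, gives a noise resilient transformation in the sense of~\cite{GZ23}, for oblivious noise.

\begin{theorem}\label{thm:algs}
Fix $p<\frac12$. There is a randomized encoding of length $O(n^{1.96})$ such that every streaming algorithm $A$ of space $S$ can be simulated on the encoded stream, under oblivious noise of rate $p$, in space $S+\polylog(n)$. Except with probability $n^{-3}$, the simulation runs $A$ once on the true input. The encoding does not depend on $A$, which may be randomized.
\end{theorem}

\paragraph{Adversaries Who Watch the Stream.} The upper bound extends to two kinds of adaptive adversaries. Both may be non-uniform and may know $x$. Since both can apply a fixed error pattern, Theorem~\ref{thm:main}(b) applies to them as well.

\begin{theorem}\label{thm:adaptive}
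Fix $\eta,c>0$ and $p<\frac12$.
\begin{enumerate}
\item[(a)] Suppose one-way functions secure against polynomial-size circuits exist, and Alice and Bob share a secret key of $n^c$ bits. With $n^{O(c)}$ extra space and negligible extra failure probability, the code of Theorem~\ref{thm:main}(a) can be made to tolerate any polynomial-size adversary that sees the whole transmission and flips at most $pm$ bits.
\item[(b)] Let $\log n\le\sigma\le n$. There is a stream code of length $m=n^{\alpha+\eta}\sigma^{O(1)}$ and space $\sigma^{O(1)}$, with no shared key, that fails with probability at most $n^{-3}$ against the following adversaries. The adversary reads the transmission once with $\sigma$ bits of memory, decides on the fly which bits to flip, and never flips more than $m/100$ bits.
\end{enumerate}
\end{theorem}

\subsection{Discussion}

We do not determine the value of $\alpha$. Our proof that $\alpha>1$ gives only a tiny margin, and we have not optimized the bound $1.958$. The constants hidden in the construction are large.

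Theorem~\ref{thm:main}(b) concerns decoders that write out $x$. It is conjectured in~\cite{GGS24} that, against an adversary who knows the codeword, quadratic length is needed even to compute Boolean streaming functions. We do not settle that conjecture. Theorem~\ref{thm:algs} shows that its analogue for oblivious noise is false.

\subsection{Related Works}

\paragraph{Stream Decoding.} The closest works are \cite{GZ23} and \cite{GGS24}. Our Lemma~\ref{lem:code-to-schedule} builds on the observation of~\cite{GGS24} that a block of the stream can serve only a few message positions, and the barriers in Section~\ref{sec:above-one} are in the spirit of their attack. Franklin, Gelles, Ostrovsky and Schulman~\cite{FGOS15} code streams at constant rate using shared randomness, but do not restrict the receiver's memory.

\paragraph{Restricted Channels.} Lipton~\cite{Lip94} introduced computationally bounded channels, and Theorem~\ref{thm:adaptive}(a) uses his masking idea. Guruswami and Smith~\cite{GS16} gave codes of optimal rate for oblivious noise, and we use their method to protect short packets. Shaltiel and Silbak~\cite{SS21} gave codes of optimal rate for space-bounded channels. The decoders in these works store the received word. Cheng, Li and Zheng~\cite{CLZ20} use randomized encoders to decode a single bit locally at constant rate.

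\paragraph{Combinatorics of Trees.} The success probability of our nested two-slot gadget is a tree version of Pajor's form of the Sauer--Shelah lemma~\cite{Paj85}; compare the counting argument of Pach, Solymosi and Tardos~\cite{PST12}. Lemma~\ref{lem:embed} recasts the fact that changing $O(\sqrt D)$ out of $D$ coin flips online can force any event of constant probability. This is due to Lichtenstein, Linial and Saks~\cite{LLS89}, and our proof follows the style of~\cite{EMM20}.

\section{Overview of Techniques}

Cut $x$ into $N$ pieces, called \emph{items}, and cut time into \emph{slots}. In each slot Alice offers a menu of items, each labeled with its index. The noise kills some slots. In a live slot, Bob takes the next item he needs if it is on the menu. The cost is the number of slots times the size of the menus.

Offering all $N$ items in each of $O(N)$ slots works and has quadratic cost. We want Alice to do better by choosing her menus at random.

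\paragraph{A two-slot gadget.} Suppose there are two slots and Alice flips a coin. On heads she sends two different items, and on tails she sends one item twice. If a fraction $\beta\in\{0,\frac12,1\}$ of the slots is live, Bob gets everything with probability exactly $\beta$.

Success with probability at least the live fraction is preserved under nesting. With $L$ coins we get $2^L$ slots and the same guarantee, no matter which slots are live. The number of items is $2^{\#\text{heads}}$, which is typically about $2^{L/2}$. So far we have only found a second route to quadratic cost.

\paragraph{Keeping the lucky half.} Half of the time the number of heads exceeds $L/2$, typically by $\Theta(\sqrt L)$. These lucky outcomes beat the quadratic tradeoff by a factor $2^{\Theta(\sqrt L)}$, but they contribute only $\beta-\frac12$ to the guaranteed success probability.

We replace the unlucky outcomes by the naive scheme: choose $d$ uniformly up to half the number of slots, and offer all $d$ items in every slot. This supplies exactly the missing success probability, and typically loses only a constant factor against the quadratic tradeoff. For $L=25$ the gain outweighs the loss. Nesting the resulting gadget turns a constant gain into a polynomial one.

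\paragraph{The converse.} An arbitrary code need not look like a sequence of menus. However, each dyadic interval of the stream reveals only a few items, and sampling from these at every scale gives menus that keep up with the decoder. These menus tolerate only a small noise rate. To amplify it, we write slot numbers in binary and let a longer slot number offer the menus of all its long subsequences. This costs a subpolynomial factor and produces a gadget.

\paragraph{Why the exponent exceeds one.} We arrange the slots in a tree, mark nodes at random, and kill the slots that have too many marked ancestors. At every level Alice must either pay for repetition or let Bob's route pass through a marked node. A potential function shows that these losses multiply across the levels.

\paragraph{Outline.} Section~\ref{sec:prelims} collects preliminaries. Section~\ref{sec:gadgets} defines $\alpha$ and shows that $\alpha<1.958$. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two parts of Theorem~\ref{thm:main}, and Section~\ref{sec:above-one} shows that $\alpha>1$. Section~\ref{sec:adaptive} proves Theorem~\ref{thm:adaptive}.

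\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation.}
\begin{itemize}
\item We write $\log$ for the binary logarithm, $\ln$ for the natural one, and $[n]=\{1,\ldots,n\}$.
\item The \emph{density} of $A\subseteq[T]$ is $|A|/T$.
\item A \emph{dyadic interval} is a set $\{j\ell+1,\ldots,(j+1)\ell\}$, where $j\ge0$ and $\ell$ is a power of two.
\item We set $w=\lceil\log n\rceil+1$ and assume that $n$ is large. Hidden constants may depend on fixed parameters such as $p$ and $\eta$.
\end{itemize}

\subsection{Error-Correcting Codes and Hashing}

\begin{theorem}[\cite{GS00}]\label{thm:list}
For every $\eps>0$ and $\kappa$ there is an explicit binary linear code of dimension $\kappa$, length $\poly(\kappa/\eps)$ and relative distance at least $\frac12-\eps$. All codewords within relative distance $\frac12-\eps$ of a given word can be listed in time $\poly(\kappa/\eps)$.
\end{theorem}

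\begin{theorem}[Leftover hash lemma; see \cite{DORS08}]\label{thm:lhl}
Let $u,v$ be independent and uniform in $\F^t$ for a finite field $\F$, and let $Z$ be a function of $u$ taking at most $z$ values. Then $(Z,v,\langle u,v\rangle)$ is within statistical distance $\sqrt{z|\F|^{1-t}}$ of $(Z,v,U)$, where $U$ is independent and uniform in $\F$.
\end{theorem}

The next lemma follows~\cite{GS16} and uses the manipulation detection code of~\cite{CDFPW08}.

\begin{lemma}\label{lem:packet}
Fix $\eps>0$. There is a randomized encoding $\mathsf E$ of $3w$-bit strings into $\ell=\polylog(n)$ bits, and a deterministic $\polylog(n)$-time decoder $\mathsf D$, with the following property. For every $\mu$ and $e$, with probability at least $1-n^{-10}$, the value $\mathsf D(\mathsf E(\mu)\oplus e)$ is $\mu$ or $\bot$, and it is $\mu$ if $e$ has weight at most $(\frac12-\eps)\ell$.
\end{lemma}

\begin{proof}
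View $\mu$ as an element of the field of size $2^{12w}$. Call a triple \emph{valid} if it has the form $(\mu',r',r'^3+\mu' r')$. The encoder picks a uniform $r$ and encodes $(\mu,r,r^3+\mu r)$ by Theorem~\ref{thm:list}. The decoder lists the triples within relative distance $\frac12-\eps$. If exactly one is valid it outputs the first entry of that triple, and otherwise it outputs $\bot$.

By linearity, the list consists of the true triple plus the offsets whose codewords are within that distance of $e$. There are $\polylog(n)$ offsets, and they do not depend on $r$. An offset $(\Delta_1,\Delta_2,\Delta_3)$ gives a valid triple exactly when
\[
\Delta_2r^2+(\Delta_2^2+\Delta_1)r+\Delta_2^3+(\mu+\Delta_1)\Delta_2+\Delta_3=0 .
\]
For a nonzero offset this is a nonzero polynomial in $r$, so it has at most two roots. A union bound finishes the proof.
\end{proof}

\section{Schedules and Gadgets}\label{sec:gadgets}

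\begin{definition}[Schedules]
A \emph{schedule} with $T$ slots and \emph{width} $W\ge1$ is a sequence $M=(M_1,\ldots,M_T)$ of sets of positive integers, each of size at most $W$. The sets are \emph{menus}, their elements are \emph{items}, and the \emph{cost} is $TW$. The schedule \emph{delivers $N$ items on} $A\subseteq[T]$ if there are $t_1<\cdots<t_N$ in $A$ with $i\in M_{t_i}$ for all $i$.

A random schedule, with $T$ and $W$ fixed, is \emph{$(\beta,\rho)$-reliable for $N$ items} if for every $A$ of density at least $\beta$ it delivers $N$ items on $A$ with probability at least $\rho$.
\end{definition}

\begin{definition}[Gadgets]\label{def:gadget}
A \emph{gadget} on $b$ slots is a finitely supported random triple $(M,W,d)$, where $M$ is a schedule with $b$ slots and width $W$, and $d\ge 1$, such that
\[
\Pr[M\text{ delivers $d$ items on }A]\ge |A|/b\qquad\text{for all }A\subseteq[b].
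\]
Its \emph{exponent} is $\E[\log(bW)]/\E[\log d]$, taken to be infinite if $\E[\log d]=0$. We define $\alpha$ to be the infimum of the exponents of all gadgets.
\end{definition}

For a fixed support, the gadget condition is a system of rational linear inequalities in the probabilities. So $\alpha$ is approached by gadgets with rational probabilities. We ignore the exponentially small error of sampling rational distributions with fair coins.

\begin{lemma}\label{lem:product}
Let $(M,W,d)$ and $(M',W',d')$ be independent gadgets on $b$ and $b'$ slots. Then there is a gadget on $bb'$ slots with width $WW'$ and $dd'$ items.
\end{lemma}

\begin{proof}
Order the slots $[b]\times[b']$ lexicographically. Give slot $(t,t')$ the menu
\[
\{(i-1)d'+i' : i\in M_t,\ i'\in M'_{t'}\cap[d']\}.
\]
Fix $A\subseteq[b]\times[b']$ and put $A_t=\{t':(t,t')\in A\}$. Let $B$ be the set of $t$ such that $M'$ delivers $d'$ items on $A_t$. Then $\E|B|\ge|A|/b'$. If $M$ delivers $d$ items on $B$, the product delivers $dd'$ items on $A$. Since $B$ is independent of the first gadget, this has probability at least $\E|B|/b\ge|A|/(bb')$.
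\end{proof}

\begin{lemma}\label{lem:power}
Fix a gadget of finite exponent $\gamma$, and $\beta\in(0,1)$. For every $N\ge2$ there is a random schedule of cost at most $N^\gamma 2^{O(\sqrt{\log N})}$ that is $(\beta,\beta/2)$-reliable for $N$ items. If the gadget has rational probabilities, the schedule can be sampled in time $\poly(N)$.
\end{lemma}

\begin{proof}
Let $\mu=\E\log d$ and $\nu=\E\log W$. In the product of $h$ independent copies, the logarithms of the number of items and of the width are sums of $h$ independent bounded variables. By Chebyshev's inequality there is a constant $c$ such that, with probability at least $1-\beta/2$, the first sum is at least $h\mu-c\sqrt h$ and the second is at most $h\nu+c\sqrt h$.

Take the least $h$ with $h\mu-c\sqrt h\ge\log N$, so that $h=(\log N)/\mu+O(\sqrt{\log N})$. Use the product when the event above holds, and empty menus otherwise. On a set of density at least $\beta$, the success probability is at least $\beta-\beta/2$. The cost is at most $2^{h(\log b+\nu)+c\sqrt h}$.
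\end{proof}

\begin{theorem}\label{thm:below-two}
$\alpha<1.958$.
\end{theorem}

\begin{proof}
The following is a gadget on two slots with width $1$. With probability $\frac12$ take $M=(\{1\},\{2\})$ and $d=2$, and otherwise take $M=(\{1\},\{1\})$ and $d=1$. By Lemma~\ref{lem:product}, its $25$-fold product is a gadget on $b=2^{25}$ slots with width $1$, in which $\log d$ has distribution $\mathrm{Bin}(25,\frac12)$. In particular $\Pr[\log d\ge13]=\frac12$.

Sample this product, and keep it if $\log d\ge 13$. Otherwise, choose a new $d$ uniformly from $[b/2]$, let every menu be $[d]$, and set $W=d$.

Fix $A$ of density $\beta$. The probability that we keep the product and it succeeds on $A$ is at least $\max(0,\beta-\frac12)$. The replacement succeeds exactly when $d\le|A|$, so the probability that we use it and it succeeds is $\min(\beta,\frac12)$. These add up to $\beta$, so we have a gadget.

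The kept outcomes contribute
\[
X=2^{-25}\sum_{j\ge13}j\binom{25}{j}=\frac{25}{4}+\frac{25}{2^{26}}\binom{24}{12}>7.257
\]
to $\E\log d$, where $\binom{24}{12}=2704156$. The replacement contributes
\[
Y=\frac{\log((b/2)!)}{b}\ge\frac12\left(24-\frac1{\ln 2}\right)>11.278
\]
to each of $\E\log d$ and $\E\log W$. The exponent is $(25+Y)/(X+Y)$, which decreases in both $X$ and $Y$. It is therefore less than $36.278/18.535<1.958$.
\end{proof}

\section{Noise Resilient Streaming for Oblivious Noise}\label{sec:upper}

We prove Theorem~\ref{thm:main}(a). We may assume that $\alpha+\eta<2$. The main step is a scheme for a channel that only drops packets.

\begin{lemma}\label{lem:drop}
Fix $\beta\in(0,\frac12)$ and let $\log n\le s\le n$. There is a randomized sender that turns $x$ into $J=O(s(n/s)^{\alpha+\eta}\log n)$ packets of $3w$ bits, and a deterministic receiver of space $O(s)$, with the following property. For every $x$ and every $G\subseteq[J]$ of density at least $2\beta$, with probability at least $1-2n^{-4}$, the receiver outputs $x$ on every subsequence of the packets that includes those indexed by $G$. Both run in polynomial time.
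\end{lemma}

\subsection{Statement of Algorithm}

Let $\F$ be the field of size $2^w$, let $k=\lceil s/w\rceil\le|\F|/2$, and let $N=\lceil n/s\rceil+1$. Pad $x$ with zeros and cut it into $N$ chunks of $k$ field elements. View chunk $i$ as the values, at $k$ fixed points, of a polynomial $P_i$ of degree less than $k$.

\paragraph{Alice.}
\begin{enumerate}
\item Fix a rational gadget of exponent less than $\alpha+\eta$. Draw $\lceil(8/\beta)\ln n\rceil$ independent schedules for $N$ items from Lemma~\ref{lem:power}. Take their union slot by slot, and discard the items above $N$. Call the result $M$, and let $T$ and $W$ be its number of slots and its width bound.
\item For each slot $t$ in order, send $Q=\lceil(2W/\beta)(2k+80\ln n)\rceil$ independent packets $(i,a,P_i(a))$, with $i$ uniform in $M_t$ and $a$ uniform in $\F$. If $M_t$ is empty, send dummy packets with $i=0$.
\end{enumerate}

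\paragraph{Bob.} He keeps a counter $i$, initially $1$, and a table, initially empty.
\begin{enumerate}
\item When a packet has index $i$ and a point $a$ that is not in the table, he stores the point and its value. He ignores all other packets.
\item When the table has $k$ entries, he interpolates $P_i$, writes chunk $i$ without the padding, clears the table, and increases $i$.
\end{enumerate}
Bob never needs to learn the schedule.

\subsection{Proof of Theorem~\ref{thm:main}(a)}

\subsubsection{Algorithmic Complexity}

By Lemma~\ref{lem:power}, $TW=O(N^{\alpha+\eta}\log n)$. The number of packets is $J=TQ=O(TWs)$, as Lemma~\ref{lem:drop} claims. In particular $2J\le n^3$. Bob's table takes $O(s)$ bits, and Lagrange interpolation takes $O(\log n)$ further bits. All steps take polynomial time.

\subsubsection{Correctness}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
Call a slot \emph{live} if at least a $\beta$ fraction of its packets are indexed by $G$. At least a $\beta$ fraction of the slots are live, since otherwise $|G|<2\beta J$. The live set does not depend on Alice's coins. Hence, except with probability $(1-\beta/2)^{(8/\beta)\ln n}\le n^{-4}$, there are live slots $t_1<\cdots<t_N$ with $i\in M_{t_i}$.

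Condition on $M$, and expose the packets of slot $t_i$ indexed by $G$ one at a time. As long as fewer than $k$ distinct points of $P_i$ have appeared, the next packet supplies a new one with probability at least $1/(2W)$. There are at least $\beta Q$ trials, and $\beta Q/(2W)\ge2k+80\ln n$. By the Chernoff bound, $k$ distinct points appear except with probability $n^{-10}$.

Suppose this happens for every $i$. Every packet Bob receives is genuine, so all he writes is correct. By induction on $i$, he has written chunk $i$ by the end of slot $t_i$.
\end{proof}

To prove the theorem, let $\eps=\frac12-p$ and $\beta=\eps/2$. Alice encodes each packet with fresh coins by Lemma~\ref{lem:packet}, applied with parameter $\eps/2$. Bob decodes each block and drops it if the result is $\bot$.

Fix the error pattern, and let $G$ be the set of blocks in which at most a $\frac12-\frac\eps2$ fraction of the bits are flipped. The other blocks form at most a $\frac{1-2\eps}{1-\eps}\le1-\eps$ fraction, so $G$ has density at least $2\beta$. Except with probability $Jn^{-10}$, Bob obtains a subsequence of the packets that includes $G$. The total failure probability is at most $2n^{-4}+n^{-7}\le n^{-3}$. Lemma~\ref{lem:packet} multiplies the length by $\polylog(n)$ and adds $\polylog(n)$ space. \qed

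\section{The Matching Lower Bound}\label{sec:lower}

We prove Theorem~\ref{thm:main}(b). A decoder for bit flips also handles erasures, by filling the erased positions with random bits. So it suffices to treat erasures.

Let $R$ denote all the randomness, which both parties can read for free. At each step, the decoder's new state and the string it writes are arbitrary functions of $R$, the time, its $s$-bit state, and the received symbol. For each $x$ and each fixed set of at most $pm$ erased positions, it outputs $x$ with probability at least $\frac23$.

With no erasures and $R$ fixed, the decoder has at most $2^m$ outputs, so $m\ge n$. This proves the bound when $n/s\le\log^3n$. We therefore assume that $n/s>\log^3 n$ and $n\le m\le n^2$.

\subsection{From Codes to Gadgets}

The proof rests on two lemmas.

\begin{lemma}\label{lem:code-to-schedule}
There is a random schedule with $T=2^L\le m/(6s)$ slots and width $O(\log^2n)$ that is $(1-p/4,\frac12)$-reliable for $N=\lfloor n/(12s(2L+6))\rfloor$ items.
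\end{lemma}

\begin{lemma}\label{lem:embed}
Let $\beta,\delta\in(0,1)$, and let $L,k\ge0$ be integers such that $D=L+k\ge4$ and $k\ge2\sqrt D\,(1+\ln(1/\beta))/\delta$. Let $A\subseteq\{0,1\}^D$ have density at least $\beta$. Then there are a set $U\subseteq\{0,1\}^L$ of density at least $1-\delta$ and a map $\varphi:U\to A$, strictly increasing in the lexicographic order, such that each $u\in U$ is a subsequence of $\varphi(u)$.
\end{lemma}

We first deduce the theorem, and prove the lemmas in Sections~\ref{sec:proof-schedule} and~\ref{sec:proof-embed}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Take the random schedule $M$ of Lemma~\ref{lem:code-to-schedule}. Let $W$ be its width, and discard the items above $N$. Put $\delta=p/4$ and $\beta=1/\log n$. Since $L\le2\log n$, Lemma~\ref{lem:embed} applies with some $k=O(\sqrt{\log n}\log\log n)$. Let $D=L+k$ and $b=2^D$. Identify slots with binary strings in lexicographic order.

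Define a schedule $M^*$ on $b$ slots as follows. Draw $D$ independent copies of $M$. The menu of slot $t$ is the union, over these copies and over all length-$L$ subsequences $u$ of $t$, of the menus $M_u$. Also add item $j$ to the $j$'th menu, for each $j\le N$. The width is at most $W^*=D^{k+1}W+1$.

Let $A\subseteq[b]$ have density at least $\beta$, and take $U$ and $\varphi$ from Lemma~\ref{lem:embed}. They depend only on $A$. If some copy of $M$ delivers $N$ items on $U$, then $M^*$ delivers $N$ items on $\varphi(U)\subseteq A$. So $M^*$ succeeds on $A$ with probability at least $1-2^{-D}=1-1/b$. It always succeeds on $[b]$, since $N\le T\le b$.

Now form a gadget. With probability $\beta$, let every menu be $\{1\}$ and set $W=d=1$. Otherwise use $(M^*,W^*,N)$. A nonempty set of density at most $\beta$ is handled by the first branch. On a proper subset of density more than $\beta$, the success probability is at least $1-1/b$, which is at least its density. On the full set it is $1$. By the definition of $\alpha$,
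\[
\alpha(1-\beta)\log N\le\log(bW^*)=\log T+O(k\log D).
\]
Here $\alpha\beta\log N\le2$, $T\le m/s$, $N=\Omega(n/(s\log n))$ and $k\log D=O(\sqrt{\log n}(\log\log n)^2)$. The bound follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:code-to-schedule}}\label{sec:proof-schedule}

Let $x$ be uniform and let $y$ be its encoding. Put $a=12s$, and let $T=2^L$ be the least power of two with $aT\ge m$, so that $aT<2m$. Cut the stream into $T$ slots of $a$ bits, where the last slots may be short or empty. There are at most $n^2$ dyadic intervals $I\subseteq[T]$. Write $y_I$ for the part of $y$ in $I$.

Cut $x$ into \emph{atoms} of $a$ bits, ignoring any remainder. Item $c\in[N]$ stands for the $c$'th group of $2L+6$ consecutive atoms. Call a value of an atom \emph{likely for $I$} if it has probability at least $2^{-a/2}$ given $(R,y_I)$. Each atom has at most $2^{a/2}$ likely values. The atom is \emph{visible in $I$} if its true value is likely for $I$. Let $V_I$ be the set of items that contain an atom visible in $I$.

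\paragraph{The schedule.} For each slot $t$ and each of the $L+1$ dyadic intervals $I\ni t$ with $V_I\ne\emptyset$, put $\lambda=\lceil12\ln n\rceil$ independent uniform elements of $V_I$ into $M_t$. The width is $(L+1)\lambda=O(\log^2n)$. The schedule depends on $x$, $R$ and these samples, but not on any erasure pattern.

\paragraph{Few atoms are visible.} Fix $R$, an interval $I$, a possible value of $y_I$, and a set of $3|I|$ atoms. The fraction of messages in which all these atoms take likely values is at most $2^{-3|I|a/2}$. Sum over at most $2^{a|I|}$ values of $y_I$ and $n^{3|I|}$ sets of atoms. The result is at most $(n^32^{-a/2})^{|I|}\le n^{-3}$. So, except with probability $1/n$,
\begin{equation}\label{eq:few}
\text{every dyadic interval $I$ has fewer than $3|I|$ visible atoms.}
\end{equation}

\paragraph{Written atoms are visible.} Fix a set of live slots of density at least $1-p/4$. Let $E$ be the union of all dyadic intervals in which at least half the slots are dead. The maximal such intervals are disjoint, so $|E|\le pT/2$. Run the decoder with the slots of $E$ erased. This erases at most $pm$ bits, so the decoder succeeds with probability at least $\frac23$.

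Given $(R,y_I)$, the string written during $I$ is determined by the state at the start of $I$, so it has at most $2^s$ possible values. Those of length at most $n$ have at most $n2^s$ substrings of length $a$ in total. The probability that a given atom equals one of these substrings and is not visible in $I$ is at most $n2^{s-a/2}\le n^{-4}$. If $I\subseteq E$, the substrings depend only on $R$, and the atom equals one of them with probability at most $n2^{s-a}\le n^{-4}$. We take a union bound over intervals and atoms. Except with probability $2/n$, if the decoder succeeds then
\begin{equation}\label{eq:written}
\text{any atom written entirely during a dyadic interval $I$ is visible in $I$, and $I\not\subseteq E$.}
\end{equation}

\paragraph{Delivery.} Suppose that the decoder succeeds and that \eqref{eq:few} and \eqref{eq:written} hold. Then at most two whole atoms are written in any one slot.

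Let the first and last bits of item $c$ be written in slots $f_c$ and $l_c$. At most three of its atoms have a bit written in $f_c$, and likewise for $l_c$. So at least $2L$ of its atoms are written strictly between these slots. That range is a disjoint union of at most $2L$ dyadic intervals, and each of the at most $2L-1$ boundaries between them splits at most one atom. Hence some atom of item $c$ is written entirely during one such interval $I_c$.

The intervals $I_1,\ldots,I_N$ are disjoint and in increasing order, because $l_c\le f_{c+1}$. By \eqref{eq:written}, $c\in V_{I_c}$ and more than half the slots of $I_c$ are live. By \eqref{eq:few}, the probability that $c$ is sampled in none of these live slots is at most
\[
\left(1-\frac1{3|I_c|}\right)^{\lambda|I_c|/2}\le\exp(-\lambda/6)\le n^{-2}.
\]
So the schedule delivers $N$ items with probability at least $\frac23-\frac4n\ge\frac12$. \qed

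\subsection{Proof of Lemma~\ref{lem:embed}}\label{sec:proof-embed}

For a prefix $v$, let $\rho(v)$ be the fraction of its length-$D$ extensions that lie in $A$. We build a string one bit at a time. At prefix $v$, write $\rho(v0)=(1-z)\rho(v)$ and $\rho(v1)=(1+z)\rho(v)$. If $|z|\ge D^{-1/2}$, append the bit that increases $\rho$, and call the step \emph{forced}. Otherwise append the next unread bit from a sequence of fair coins. The value of $\rho$ stays positive, so the final string lies in $A$.

A forced step raises $\ln\rho$ by at least $\ln(1+D^{-1/2})\ge1/(2\sqrt D)$. Any other step changes it by $\frac12\ln(1-z^2)\ge-1/D$ in expectation. The total change is at most $\ln(1/\beta)$. So the number $F$ of forced steps satisfies $\E F\le2\sqrt D(1+\ln(1/\beta))$, and $\Pr[F>k]\le\delta$ by Markov's inequality.

Let $U$ be the set of $u\in\{0,1\}^L$ that begin some coin sequence with $F\le k$. Then $U$ has density at least $1-\delta$. For each $u\in U$, fix such a sequence and let $\varphi(u)$ be the string it produces. At least $L$ coins are read, so $u$ is a subsequence of $\varphi(u)$. If $u<u'$, the two constructions agree until they read the first coin on which $u$ and $u'$ differ. There the first appends $0$ and the second appends $1$, so $\varphi(u)<\varphi(u')$. \qed

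\section{The Exponent Exceeds One}\label{sec:above-one}

\begin{theorem}\label{thm:above-one}
There is an integer $b\ge 16$ such that every random schedule with $T$ slots and width $W$ that is $(\frac12,\frac14)$-reliable for $N$ items satisfies $N\le65b\,(TW)^{1-1/\log b}$.
\end{theorem}

Apply this to the schedules of Lemma~\ref{lem:power} with $\beta=\frac12$, and let $N\to\infty$. It follows that every gadget has exponent at least $(1-1/\log b)^{-1}$. Thus $\alpha>1$, which completes Theorem~\ref{thm:main}.

\subsection{Statement of the Attack}

Let $K=512$. For a power of two $q\ge4K$, put $b=q^3$, $\Lambda=Kb$ and $\theta=1/(4\log\Lambda)$. Since $1/\theta=O(\log q)$, we can fix $q$ so large that
\begin{equation}\label{eq:q}
(1-\theta^{2K})^{q/(4K^2)}\le\frac1{Kb}.
\end{equation}
We may assume $T\ge2$. Choose $h$ with $T\le b^h<bT$, and pad the schedule with empty menus to $b^h$ slots. View the slots, in order, as the leaves of a complete $b$-ary tree.

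Mark each non-root node independently with probability $\theta$. A slot is \emph{live} if its path from the root contains at most $4\theta h$ marked nodes. By Markov's inequality, each slot is dead with probability at most $\frac14$. So with probability at least $\frac12$, at least half of the original $T$ slots are live. By reliability and averaging, some fixed schedule delivers $N$ items on the live set with probability at least $\frac18$. We work with this schedule from now on.

\subsection{Proof of Theorem~\ref{thm:above-one}}

A \emph{cell} is a dyadic interval of items. A cell $C$ is \emph{$k$-open at a node $v$} if its items can be collected in order from strictly increasing slots in the subtree of $v$, where the path from $v$ to each slot used has at most $k$ marked nodes, not counting $v$. No cell is $(-1)$-open.

A cell $C$ with $|C|\ge4b$ splits into $8q$ equal \emph{large} subcells, and also into $4b$ equal \emph{small} subcells. Each large subcell consists of $b/(2q)$ small ones. The following lemma handles one level of the tree.

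\begin{lemma}\label{lem:level}
Let $v$ have children $v_1,\ldots,v_b$, let $|C|\ge4b$ and $k\ge0$, and condition on all marks strictly below the children. Let $X$ be the number of pairs $(j,C')$ in which $C'$ is a large subcell of $C$ that is $k$-open at $v_j$. Let $Y$ and $Y'$ be the corresponding numbers for small subcells that are $k$-open and $(k-1)$-open, respectively. Then
\[
\Pr[C\text{ is $k$-open at }v]\le X+Y'+\frac{Y}{Kb}.
\]
\end{lemma}

We prove it in Section~\ref{sec:proof-level}. Define
\[
\Psi_v(k)=\sum_{C\text{ $k$-open at }v}|C|^2,\qquad \Phi_v=\sum_{k\ge0}\Lambda^{-k}\Psi_v(k).
\]
Let $v$ have height $i\ge1$. Its menus contain at most $Wb^i$ items, so at most $Wb^i/\ell$ cells of length $\ell$ are $k$-open at $v$. Cells shorter than $4b$ therefore contribute at most $4Wb^{i+1}$ to $\Psi_v(k)$.

For the longer cells, multiply the bound of Lemma~\ref{lem:level} by $|C|^2$ and sum over $C$. Each cell is a large subcell of at most one $C$ and a small subcell of at most one $C$. Hence
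\[
\E\Psi_v(k)\le\left(64q^2+\frac{16b}{K}\right)\sum_j\E\Psi_{v_j}(k)+16b^2\sum_j\E\Psi_{v_j}(k-1)+4Wb^{i+1}.
\]
We have $64q^2\le16b/K$ and $16b^2/\Lambda=16b/K$. Summing over $k$ with weights $\Lambda^{-k}$ gives
\[
\E\Phi_v\le\frac{48b}{K}\sum_j\E\Phi_{v_j}+8Wb^{i+1}\le\frac b8\sum_j\E\Phi_{v_j}+8Wb^{i+1}.
\]
At a leaf, $\Phi_v\le2W$. Unrolling the recurrence,
\[
\E\Phi_{\mathrm{root}}\le\left(\frac{b^2}8\right)^h\left(2W+8Wb\sum_{i\ge1}(8/b)^i\right)\le130W\left(\frac{b^2}8\right)^h.
\]

If $N$ items are delivered on the live set, then a cell of length more than $N/2$ is $\lfloor4\theta h\rfloor$-open at the root. In that case $\Phi_{\mathrm{root}}\ge\Lambda^{-4\theta h}N^2/4=2^{-h}N^2/4$. This happens with probability at least $\frac18$, so $N^2\le4160\,W(b/2)^{2h}$. Therefore
\[
N\le65\sqrt W\,(b^h)^{1-1/\log b}\le65b\,(TW)^{1-1/\log b}. \qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:level}}\label{sec:proof-level}

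The bound is trivial unless $X=Y'=0$ and $Y<Kb$, so assume this. Call a child \emph{heavy} if more than $Kb/q$ small subcells are $k$-open at it, and \emph{light} otherwise. There are fewer than $q$ heavy children.

For each offset $o\in\{0,\ldots,b-1\}$ we build a \emph{barrier}. Skip the first $o$ small subcells. Then assign consecutive runs of small subcells to $v_1,\ldots,v_b$ in order, giving one subcell to each light child and $b/q$ subcells to each heavy child. This uses at most $3b$ of the $4b$ small subcells. Let $J_o$ be the set of light children whose assigned subcell is $k$-open at them. These sets are determined by the conditioning.

Suppose that $C$ is $k$-open at $v$, and fix a way of collecting it. We claim that every $J_o$ contains an unmarked child. Let $j$ be the least index such that the last item of the $j$'th run is collected in one of $v_1,\ldots,v_j$. The index $b$ has this property, so $j$ exists. By minimality, the whole $j$'th run is collected inside $v_j$. This child is not heavy, because a heavy run contains a large subcell and $X=0$. It is not marked, because $Y'=0$. This proves the claim.

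If some $J_o$ is empty, the probability in the lemma is zero. So assume that all of them are nonempty, which gives $Y\ge1$. Different offsets assign different subcells to a given light child. Hence $\sum_o|J_o|\le Y<Kb$, and each child lies in $J_o$ for at most $Kb/q$ offsets.

At least $b/2$ offsets have $|J_o|\le2K$. Each such set meets $J_{o'}$ for at most $2K^2b/q$ offsets $o'$, counting $o$ itself. A greedy choice gives at least $q/(4K^2)$ pairwise disjoint sets of size at most $2K$. These sets are fully marked independently, each with probability at least $\theta^{2K}$. By \eqref{eq:q}, the probability that none is fully marked is at most $1/(Kb)\le Y/(Kb)$. \qed

\section{Noise Resilient Streaming for Adaptive Adversaries}\label{sec:adaptive}

We prove Theorem~\ref{thm:adaptive}. In both parts we hide Alice's coins from the adversary, so that the noise is effectively oblivious.

\subsection{Efficient Adversaries}

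One-way functions give pseudorandom functions~\cite{GGM86,HILL99}. Alice adds to bit $t$ of her codeword the value at $t$ of a pseudorandom function under the shared key. Bob removes this mask as he reads, using $n^{O(c)}$ space.

If the mask were truly random, the transmission would be uniform and independent of the encoder's coins. The error pattern would then be independent of those coins too, and Theorem~\ref{thm:main}(a) would apply. The whole experiment is computed by a polynomial-size circuit. So the pseudorandom mask changes the failure probability negligibly. \qed

\subsection{Small-Memory Adversaries}

We use the idea of bounded-storage secrecy~\cite{Mau92}. Since the adversary is non-uniform, we may assume that it is deterministic.

\paragraph{The code.} Let $\mathbb K$ and $\mathbb L$ be the fields of sizes $2^{20w}$ and $2^{40w}$, and identify $\mathbb L$ with $\mathbb K^2$ as sets of bit strings. Let $\mathsf C$ be the code of Theorem~\ref{thm:list} with $\eps=1/20$, which corrects a $\frac15$ fraction of errors. An \emph{envelope} with contents $\mu\in\mathbb L$ is
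\[
\mathsf C(u,0)\quad\text{followed by}\quad\mathsf C(v,\mu+\langle u,v\rangle),
\]
for fresh uniform $u,v\in\mathbb L^\sigma$. Each half has length $\ell=\sigma^{O(1)}$.

Alice produces packets $\pi_1,\ldots,\pi_J\in\mathbb K$ by Lemma~\ref{lem:drop}, with $s=\lceil\log n\rceil$ and $\beta=\frac25$. She picks a uniform key $(k_1,k_2)\in\mathbb K^2$ and sends $J$ envelopes containing it. She then sends one envelope containing $(\pi_j,k_1\pi_j+k_2)$ for each $j$.

Bob decodes each envelope. He takes the majority of the first $J$ contents as the key, using the streaming majority algorithm~\cite{BM91}. From the remaining envelopes, he passes on to the receiver of Lemma~\ref{lem:drop} those packets whose tag is correct. The length and space are as claimed.

\paragraph{Correctness.} Call an envelope \emph{intact} if at most a $\frac1{10}$ fraction of its bits are flipped. Intact envelopes are decoded correctly. Fewer than $J/5$ envelopes are not intact, so Bob always learns the key.

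Fix the adversary's state at the start of an envelope. Let $Z$ consist of its state after the first half, together with the number of flips made in that half. Then $Z$ is a function of $u$ with at most $2^\sigma(\ell+1)$ values. By Theorem~\ref{thm:lhl}, for every $\mu$, the triple $(Z,v,\mu+\langle u,v\rangle)$ is $n^{-10}$-close to its distribution under uniform contents. This triple determines the adversary's final state and whether the envelope is intact.

The \emph{trace} is the list of these final states and intactness bits over all $2J\le n^3$ envelopes. Replace the contents by uniform ones, one envelope at a time. This shows that the trace is $n^{-7}$-close to an ideal trace that is independent of the key and the packets. In the ideal trace, the intact envelopes among the last $J$ form a set $G$ of density at least $\frac45$. Lemma~\ref{lem:drop} applies to this set.

It remains to rule out forged packets. What Bob receives in place of the envelope for $\pi_j$ is determined by the adversary's starting state, the packet $\pi_j$, its tag, and the fresh $u,v$. Up to error $n^{-7}$, that state is independent of the key and $\pi_j$. Given $\pi_j$ and its tag, the tag of any other packet is uniform in $\mathbb K$. So Bob accepts a packet other than $\pi_j$ here with probability at most $n^{-7}+1/|\mathbb K|$. The total failure probability is at most
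\[
2n^{-4}+n^{-7}+J\left(n^{-7}+1/|\mathbb K|\right)\le n^{-3}. \qquad\qed
\]

\end{document}
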